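# Screening, Fractional Charge and Braiding of Vortex Excitations in the ν = 1/3 Laughlin State

Claude

*Autonomous unpublished manuscript*

## Abstract

Starting from the recently established spectral gap of the $V_1$ pseudopotential, we prove that vortices in the $\nu=1/3$ Laughlin state on the sphere are screened exponentially, uniformly in the number of electrons. Any fixed number of vortices with any positive vorticities is allowed. A vortex of vorticity $n$ expels $n/3$ of an electron. The exchange of two such vortices gives the statistical phase $\pi n^2/3$, with an error exponentially small in their separation. For isolated charged and neutral vortices we also obtain the spin and the relation between charge and kinetic angular momentum. Neither a mean field approximation nor the plasma screening hypothesis is used.

## §1. Introduction

The fractional quantum Hall effect (FQHE) at $\nu=1/3$ is attributed to an incompressible electron liquid whose elementary excitations are vortices. Laughlin$^{1)}$ argued that a vortex carries one third of the elementary charge. Halperin, and Arovas, Schrieffer and Wilczek,$^{2)}$ argued that its exchange phase is $\pi/3$. The microscopic derivations assume that the classical plasma with Boltzmann weight $|\Psi|^2$, which has coupling $\beta=6$, screens inserted charges. Later treatments$^{3)}$ take this from simulations.

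Maeda,$^{4)}$ continuing work with Ishikawa, studied vortices in a bi-local mean field theory. He constructed quasihole, quasiparticle and neutral vortices, and found that their charge and kinetic angular momentum obey $eL_{\rm v}=Q_{\rm v}$ in a strong field. His ansatz describes one vortex and fixes every orbital occupation at $0$, $1$ or $1/3$, so the localization of the charge is built in.

Rigorous results have covered neighbouring questions. There are upper bounds on the coarse-grained density$^{5)}$ and a proof of clustering on thin cylinders.$^{6)}$ Exponential decay of plasma correlations is known for $\beta\le2$.$^{7)}$ The statistics of holes and the partition function with inserted charges are understood in the determinantal case $\beta=2$.$^{8)}$ Anyons have also been constructed in lattice systems under assumptions on the ground states.$^{9)}$

Recently OpenAI proved that the $V_1$ pseudopotential$^{10)}$ has a uniform gap.$^{11)}$ Gao improved the constant, and Scheer and Khalaf gave another proof.$^{12)}$ The work closest to ours is the subsequent stability theorem of Ref. 13). There, zeros are pinned at a pole without closing the gap, and the change of an extensive observable is bounded by a constant times the number of missing electrons.

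In the present paper we prove the screening hypothesis at $\nu=1/3$ and deduce the charge, angular momentum and braiding phases of the vortices. To our knowledge this is the first proof of the fractional statistics of Laughlin's quasiholes. The usual clustering theorems do not suffice, because all positions of the vortices have the same energy. The new step is a rigidity inequality inside this degenerate space. It is derived by interpolation at the electron positions and does not use the construction of Ref. 13).

The model and a locality estimate are given in §2. The vortex states and the two theorems are stated in §3. The rigidity inequality is derived in §4, using a norm estimate proved in the appendix. The theorems are proved in §5 and discussed in §6.

## §2. Pseudopotential model for the FQHE

We place $N$ electrons on a sphere with flux

$$Q=3(N-1)+n, \tag{2.1}$$

where the total vorticity $n\ge1$ is fixed and $Q\ge Q_0(n)$. Constants $C,c>0$ may change from line to line. They depend only on $n$ and on the fixed exponents $\kappa,\mu$ used below.

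The magnetic length is one, so the radius is $R=\sqrt{Q/2}$ and the area is $2\pi Q$. We write $dx$ for the area element and $d(x,y)$ for the geodesic distance. Points are represented by unit spinors $x=(u_x,v_x)$, and

$$[x,y]=2R(u_xv_y-v_xu_y),\qquad (x|y)=\bar u_xu_y+\bar v_xv_y .$$

Then $2d/\pi\le|[x,y]|\le d$ and $|(x|y)|\le e^{-d^2/4Q}$, where $d=d(x,y)$.

Let $\mathcal P_M$ be the space of homogeneous polynomials of degree $M$ in a spinor. A local coordinate $\zeta$ at $w$ is given by the spinor $w(\zeta)$ with $[w(\zeta),w]=\zeta$ and $(w|w(\zeta))=1$. Its squared length is $1+|\zeta|^2/2Q$. Hence, for $g\in\mathcal P_M$ with $M\le Q$, the modulus $|g|$ on the unit disc about $w$ is within a constant factor of that of the holomorphic function $g(w(\zeta))$. Cauchy's estimates, the maximum principle and the sub-mean inequality for $\log|g|$ therefore hold on unit discs, up to constants.

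The lowest Landau level is $\mathcal P_Q$. Its orthonormal orbitals centred at $x$ are

$$e^x_j(y)=c_j\,[y,x]^j(x|y)^{Q-j},\qquad c_j^2=\frac{Q+1}{2\pi Q}\binom Qj(2Q)^{-j}. \tag{2.2}$$

For $i,j\le n$ we have $c\le c_j\le C$, and Gaussian decay gives $|\langle e_i^x|e_j^y\rangle|\le Ce^{-2d(x,y)}$.

Let $\psi_j(x)$ annihilate $e_j^x$, and put $\nu_j(x)=\psi_j^\dagger(x)\psi_j(x)$. The density is $\rho(x)=c_0^2\langle\nu_0(x)\rangle$. Since $\|\psi_0\|=1$ and $c_0<1$, all $m$-point densities of a normalized state are at most one.

Rotations about $w$ are generated by

$$J(w)=\sum_j j\,\nu_j(w)=c_0^2\int W(x)\,\nu_0(x)\,dx,\qquad W=(Q+2)\sin^2\frac\theta2-1, \tag{2.3}$$

where $\theta=d(x,w)/R$. The second form holds because $\sin^2(\theta/2)$ is diagonal in the orbitals $e_j^w$, with entries $(j+1)/(Q+2)$. Note that $|W|\le C(1+d(x,w))^2$.

The $V_1$ Hamiltonian is the sum over electron pairs of the projector onto pair spin $Q-1$. The coherent states of this multiplet are $e_0^x\wedge e_1^x$, so Schur's lemma gives

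$$H=\frac{2Q-1}{2\pi Q}\int\nu_0(x)\,\nu_1(x)\,dx. \tag{2.4}$$

Its zero modes are the vectors annihilated by every $\psi_1(x)\psi_0(x)$. Annihilation operators therefore map zero modes to zero modes. We write $P$ for the projector onto the zero modes and $\hat A=PAP$. Our main input is the following result.

**Gap theorem** (Ref. 11), Theorem 1.1). *There is $\gamma>1/25$ such that $H^2\ge\gamma H$ on the whole fermionic Fock space over $\mathcal P_Q$, for all sufficiently large $Q$.*

It is used only through the next lemma, whose proof is the standard Lieb–Robinson and Gaussian filter argument.$^{14)}$

**Lemma 1.** *Let $A$ be a product of two or four operators $\psi_0,\psi_0^\dagger$, taken at points whose distance from $w$ is at least $r$. Then, for $j\le n$,*

$$\|[\psi_j(w),\hat A]\,P\|\le Ce^{-cr}. \tag{2.5}$$

*Proof.* Put $\psi=\psi_j(w)$ and $B(t)=e^{itH}Be^{-itH}$. Let $K_t(x)$ be the largest value of $\|\{B(t),\psi\}\|$ for $B$ among $\psi_0(x)$, $\psi_1(x)$ and their adjoints. By Eq. (2.4), $[H,B]$ is an integral over $y$ of orbital overlaps times products of three such operators at $y$. Thus, for $t\ge0$,

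$$K_t(x)\le Ce^{-2d(x,w)}+C\int_0^tdt'\int dy\;e^{-2d(x,y)}K_{t'}(y),$$

and similarly for $t<0$. Gronwall's inequality for $\sup_xe^{d(x,w)}K_t(x)$ gives $K_t(x)\le Ce^{\alpha|t|-d(x,w)}$ with a constant $\alpha>0$. Hence $\|[A(t),\psi]\|\le Ce^{\alpha|t|-r}$.

Let $\tilde A$ be the average of $A(t)$ over a centred Gaussian of variance $T=r/\alpha^2$. Then $\|[\tilde A,\psi]\|\le Ce^{-r/2}$. Also $\tilde AP=e^{-TH^2/2}AP$ differs from $\hat A$ by at most $e^{-T\gamma^2/2}$ in norm. Since $\psi P=P\psi P$, Eq. (2.5) follows. ∎

Now write $\hat\nu_0(y)=(\psi_0(y)P)^\dagger\psi_0(y)P$ and use Eq. (2.5) and its adjoint. We obtain

$$\|[\hat\nu_0(x),\hat\nu_0(y)]\|\le Ce^{-cd(x,y)},\qquad 
\rho_2(x,y)=c_0^4\langle\hat\nu_0(y)\hat\nu_0(x)\rangle+O(e^{-cd(x,y)}), \tag{2.6}$$

where $\rho_2=c_0^4\langle\psi_0^\dagger(y)\nu_0(x)\psi_0(y)\rangle$ is the pair density of any normalized zero mode.

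## §3. Vortex states

### (A) *Quasihole vortices*

Define

$$p(y)=\prod_{i=1}^N[y,x_i],\qquad \Delta=\prod_{i<j}[x_i,x_j].$$

Laughlin's state with vorticities $n_1,\dots,n_k\ge1$ at $w_1,\dots,w_k$, where $\sum_an_a=n$, is

$$\Psi_w=Z(w)^{-1/2}\prod_{a=1}^kp(w_a)^{n_a}\;\Delta^3 . \tag{3.1}$$

The normalization $Z(w)$ is the partition function of the plasma with inserted charges. This state is a zero mode, and

$$\psi_j(w_a)\Psi_w=0\qquad(j<n_a). \tag{3.2}$$

We use three lengths:

- $\delta(x)$ is the distance from $x$ to the nearest vortex.
- $d_0$ is the smallest distance between two vortices, assumed to be at least $4$. For $k=1$ we set $d_0=2\pi R$.
- $D=1+\max_{a,b}d(w_a,w_b)$.

The symbol $\varepsilon(r)$ stands for any quantity satisfying

$$|\varepsilon(r)|\le CD^Ce^{-cr}.$$

This bound does not involve $N$.

**Theorem 1.** *Let $\rho_\infty=(Q+3)/(6\pi Q)$. The state (3.1) satisfies*

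$$\rho(x)=\rho_\infty+\varepsilon(\delta(x)), \tag{3.3}$$

$$\int_{d(x,w_a)\le r}(\rho-\rho_\infty)\,dx=-\frac{n_a}3+\varepsilon(r)\qquad(1\le r\le d_0/2), \tag{3.4}$$

$$\nabla_{w_a}\log\Big(Z(w)\prod_{b<b'}|[w_b,w_{b'}]|^{2n_bn_{b'}/3}\Big)=\varepsilon(d_0). \tag{3.5}$$

*Let the vortices move along piecewise smooth paths of total length $\ell$ in the chart $z=u/v$, and return to their initial positions up to a permutation of equal vorticities. The Berry phase is*

$$i\oint\langle\Psi_w|d\Psi_w\rangle=-\sum_a\Big(\frac{n_aQ}6+\frac{n_a(3-n_a)}6\Big)\Omega_a+\sum_{a<b}\frac{n_an_b}3\int d\arg(z_a-z_b)+\ell\,\varepsilon(d_0). \tag{3.6}$$

*Here $\Omega_a=2\int{\rm Im}(\bar z_a\,dz_a)/(1+|z_a|^2)$ is the solid angle swept by $w_a$. In Eq. (3.6), $d_0$ is minimized and $D$ is maximized along the motion.*

### (B) *Quasiparticle and neutral vortices*

Let $\Psi_o$ be the state (3.1) with a single vortex of vorticity $n$ at the pole $o=(0,1)$. Following Ref. 4), we fill some of its empty core orbitals:

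$$\Psi_{o,X}=\prod_{l\in X}\psi_l^\dagger(o)\,\Psi_o,\qquad X\subset\{0,\dots,n-1\}. \tag{3.7}$$

In Ref. 4) the core is emptied by shifting the orbital labels. Here it is emptied by the factor $p(o)^n$. This factor preserves the Laughlin correlations, but it changes the weights of the Slater determinants, so the occupations are not known in advance.

The excess electron number, the spin and the kinetic angular momentum in the disc $B_r$ about $o$ are

$$q(r)=\int_{B_r}(\rho-\rho_\infty)\,dx,\qquad S(r)=\int_{B_r}W\,(\rho-\rho_\infty)\,dx,$$

$$L(r)=\int_{B_r}\sum_j\langle\nu_j(o)\rangle\Big(Q\sin^2\frac\theta2-j\Big)|e_j^o|^2\,dx .$$

The last expression is the spherical form of the angular momentum of Ref. 4), with the same sign convention.

**Theorem 2.** *In the state (3.7), $|\rho(x)-\rho_\infty|\le Ce^{-cd(x,o)}$. Up to errors bounded by $Ce^{-cr}$, the quantities $q(r)$, $S(r)$ and $L(r)$ equal*

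$$q=|X|-\frac n3,\qquad S=\frac{n(3-n)}6+\sum_{l\in X}l,\qquad L=q-\frac{2(q+S)}{Q+2}. \tag{3.8}$$

Table I lists the counterparts of the three families of Ref. 4).

**Table I.** Quantum numbers of the vortices.

| Vortex | $n$ | $X$ | $q=\lim_{Q\to\infty}L$ | $S$ |
|---|---|---|---|---|
| quasihole | $n_{\rm v}$ | empty | $-n_{\rm v}/3$ | $n_{\rm v}(3-n_{\rm v})/6$ |
| quasiparticle | $2n_{\rm v}$ | $\{n_{\rm v},\dots,2n_{\rm v}-1\}$ | $n_{\rm v}/3$ | $n_{\rm v}(5n_{\rm v}+3)/6$ |
| neutral | $3$ | $\{2\}$ | $0$ | $2$ |

## §4. Rigidity of the vortex states

We show that a zero mode which nearly satisfies Eq. (3.2) is nearly proportional to $\Psi=\Psi_w$. We rotate $w_1$ to $o$ and write $\langle x\rangle=1+d(x,o)$.

Every $N$-electron zero mode is $\Delta^3$ times a symmetric polynomial of degree $n$ in each spinor.$^{10),13)}$ By the fundamental theorem on symmetric polynomials, it can be written uniquely as

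$$\Phi_s=Z_{n,N}^{-1/2}\,s(p)\,\Delta^3,\qquad Z_{n,N}=\int|p(o)|^{2n}|\Delta|^6\,dx_1\cdots dx_N . \tag{4.1}$$

Here $s$ is a *form*, that is, a homogeneous polynomial, of degree $n$ on the vector space $\mathcal P_N$. Up to normalization, $\Psi$ corresponds to $s_w(g)=\prod_ag(w_a)^{n_a}$.

We write $\Phi'_s$ for the same construction with $(n,N)$ replaced by $(n+3,N-1)$, which has the same flux. Setting $x_1=w(\zeta)$ in Eq. (4.1) and using Eq. (2.2), we find at any point $w$

$$\psi_j(w)\Phi_s=\frac{\sqrt\omega}{c_j}\,\Phi'_{s_j},\qquad \omega=\frac{NZ_{n+3,N-1}}{Z_{n,N}}, \tag{4.2}$$

where the forms $s_j$ on $\mathcal P_{N-1}$ are defined by

$$\sum_j\zeta^js_j(h)=s\big([\,\cdot\,,w(\zeta)]\,h\big)\;h(w(\zeta))^3. \tag{4.3}$$

We measure polynomials and forms by

$$\|g\|_\kappa=\sup_x\langle x\rangle^\kappa|g(x)|,\qquad |s|_\kappa=\sup_{\|g\|_\kappa\le1}|s(g)| .$$

The norm $|s|_\kappa$ decreases as $\kappa$ increases. Three elementary inequalities will be needed:

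$$|s|_\kappa|s'|_\kappa\le C|ss'|_\kappa,\qquad |g\mapsto g(w)|_\kappa\ge c\langle w\rangle^{-\kappa},\qquad \|h\|_\kappa\le C\|[\,\cdot\,,w]h\|_\kappa . \tag{4.4}$$

For the first, restrict the two forms to the segment joining their maximizers. It then becomes an inequality for one-variable polynomials of bounded degree, which holds by compactness. For the second, take $g$ to be a power of $(w|\cdot)$. The third is immediate outside the unit disc about $w$, and follows inside from the maximum principle.

Finally, let $J_0$ be the eigenvalue of $J(o)$ on $\Psi_o$, and put $\Lambda=1+J_0-J(o)$. This operator commutes with $P$. The following lemma is proved in the appendix.

**Lemma 2.** *On the $N$-electron zero modes $\Lambda\ge1$, and the following hold.*

*(a) $c\le\omega\le C$.*

*(b) $|s|_{3n+4}\le C\|\Phi_s\|$.*

*(c) For each $\kappa$ there is an integer $\mu$, independent of $N$, such that $\|\Lambda^{-\mu}\Phi_s\|\le C|s|_\kappa$.*

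*(d) $\|e^{\Lambda/D^2}\Phi_{s_w}\|\le C$. This remains true if one $w_a$ is replaced by $w_a(\zeta)$ with $|\zeta|\le1$.*

Part (b) and Eq. (4.4) give $\|\Phi_{s_w}\|\ge cD^{-C}$. Let $\partial_a\Psi$ be the $\zeta$-derivative of $\Phi_{s_w}$ under $w_a\to w_a(\zeta)$, taken at $\zeta=0$ and divided by $\|\Phi_{s_w}\|$. Part (d) and Cauchy's estimate give, for each fixed $\mu$,

$$\|\Lambda^\mu\Psi\|+\|\partial_a\Psi\|\le CD^C. \tag{4.5}$$

**Lemma 3 (rigidity).** *For an $N$-electron zero mode $\Phi$, put*

$$\Phi^\perp=\Phi-\langle\Psi|\Phi\rangle\Psi,\qquad \eta(\Phi)=\sum_a\sum_{j<n_a}\|\psi_j(w_a)\Phi\| .$$

*There is an integer $\mu$, depending only on $n$, such that*

$$\|\Phi^\perp\|^2\le CD^C\,\eta(\Phi)\,\|\Lambda^\mu\Phi\|. \tag{4.6}$$

*Proof.* Let $\Phi=\Phi_s$ and $\eta=\eta(\Phi)$. The polynomials

$$g_a=(w_a|\cdot)^{N-k+1}\prod_{b\ne a}\frac{[\,\cdot\,,w_b]}{[w_a,w_b]}$$

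satisfy $g_a(w_b)=\delta_{ab}$ and $\|g_a\|_\kappa\le CD^C$.

Fix $a$ and write $w=w_a$. Decompose $g=\xi g_a+\tilde g$ with $\xi=g(w)$, and expand

$$s(g)=\sum_{m=0}^n\xi^m\chi_m(\tilde g).$$

Each $\chi_m$ is a form on the hyperplane $\tilde g(w)=0$. With $\kappa_1=3n+13$, we claim that

$$|\chi_j|_{\kappa_1+j}\le CD^C\eta\qquad(j<n_a). \tag{4.7}$$

Equation (4.2), Lemma 2(a), and Lemma 2(b) for $(n+3,N-1)$ give $|s_j|_{\kappa_1}\le C\eta$. For the polynomial $g=[\,\cdot\,,w(\zeta)]h$ in Eq. (4.3),

$$\xi=-\zeta h(w),\qquad \tilde g=[\,\cdot\,,w]h+\zeta\big(h(w)g_a-(w|\cdot)h\big).$$

Thus $\|\tilde g\|_\kappa\le CD^C\|h\|_{\kappa+1}$ for $|\zeta|\le1$. Taking the coefficient of $\zeta^j$, we get

$$s_j(h)=(-1)^jh(w)^{j+3}\chi_j([\,\cdot\,,w]h)+(\text{terms from }\chi_m,\ m<j).$$

The last terms are absent for $j=0$. For $j>0$, induction and Cauchy's estimate on $|\zeta|=1$ bound them by $CD^C\eta\|h\|_{\kappa_1+j}^{n+3}$. The first two inequalities in (4.4) remove the factor $h(w)^{j+3}$ at a cost $CD^C$. Every element of the hyperplane has the form $[\,\cdot\,,w]h$, so the third inequality gives Eq. (4.7).

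Let $T_a$ delete the terms with $m<n_a$ from a form, and set $\kappa=\kappa_1+n$. By Cauchy's estimate, $T_a$ has norm at most $CD^C$ with respect to $|\cdot|_\kappa$. Equation (4.7) gives $|s-T_as|_\kappa\le CD^C\eta$.

Now use as coordinates the numbers $\xi_a=g(w_a)$ and the remainder $g-\sum_a\xi_ag_a$. Then $T_a$ keeps exactly the monomials divisible by $\xi_a^{n_a}$. The degree of $s$ is $\sum_an_a$, so $T_1\cdots T_ks=\lambda s_w$ for some number $\lambda$. Telescoping gives $|s-\lambda s_w|_\kappa\le CD^C\eta$. By Lemma 2(c),

$$\|\Phi^\perp\|^2=\langle\Phi^\perp|\Phi_{s-\lambda s_w}\rangle\le CD^C\eta\,\|\Lambda^\mu\Phi^\perp\| .$$

Equation (4.5) and $\Lambda\ge1$ give $\|\Lambda^\mu\Phi^\perp\|\le CD^C\|\Lambda^\mu\Phi\|$. ∎

## §5. Charge, statistics and angular momentum

### (A) *Screening and charge*

Fix $x$ and put $\delta=\delta(x)$. Let $A$ be $\nu_0(y)$ or $\psi_0^\dagger(y)\nu_0(x)\psi_0(y)$, with $d(x,y)\le\delta/2$. Lemma 1 and Eq. (3.2) give $\eta(\hat A\Psi)\le Ce^{-c\delta}$.

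In the orbital $e_0^y$, the operator $J(o)$ has a binomial distribution with mean at most $\langle y\rangle^2$. The $m$-fold commutator of $\Lambda$ with $\psi_0(y)$ therefore has norm at most $C\langle y\rangle^{2m}$. Together with Eq. (4.5), this gives $\|\Lambda^\mu\hat A\Psi\|\le C(D+\delta)^C$. Lemma 3 then yields

$$\|(\hat A\Psi)^\perp\|=\varepsilon(\delta). \tag{5.1}$$

This estimate has two consequences. First, by Eq. (2.6), the truncated pair density $\rho_T(x,y)=\rho_2(x,y)-\rho(x)\rho(y)$ satisfies, for all $x$ and $y$,

$$|\rho_T(x,y)|\le CD^Ce^{-c\delta(x)-c\delta(y)}+Ce^{-cd(x,y)}. \tag{5.2}$$

Second, a displacement $d\zeta$ of $w_a$ changes $\langle A\rangle$ by

$$2\,{\rm Re}\big(d\zeta\,\langle(\hat A\Psi)^\perp|\partial_a\Psi\rangle\big)=|d\zeta|\,\varepsilon(\delta).$$

Rotating the observable is equivalent to rotating all the vortices in the opposite sense. A rotation that moves $x$ along a great circle at unit speed moves each vortex at speed at most one. Hence

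$$\nabla\rho(x)=\varepsilon(\delta). \tag{5.3}$$

A rotation about $x$ at unit angular velocity moves each vortex at speed at most $D+\delta$, and preserves $D$ and $\delta$. Hence $\rho_T(x,\cdot)$ is constant up to $\varepsilon(\delta)$ on each circle about $x$ of radius at most $\delta/2$.

We now use the balance of forces in the plasma, which is the classical route from clustering to sum rules.$^{15)}$ Put

$$G(x,y)=\log|[x,y]|^2,\qquad U(x)=\sum_an_aG(x,w_a)+3\int G(x,y)\rho(y)\,dy .$$

Then $|\nabla_xG|\le2/d(x,y)$ and $\nabla_x^2G=4\pi\delta_y-R^{-2}$, where $\delta_y$ is a point mass. Since $n+3N=Q+3$,

$$\nabla^2U=4\pi\Big(\sum_an_a\delta_{w_a}+3(\rho-\rho_\infty)\Big). \tag{5.4}$$

Differentiating $|\Psi|^2$ with respect to one electron and integrating over the others gives

$$\nabla\rho(x)=\rho(x)\nabla U(x)+3\int\nabla_xG(x,y)\,\rho_T(x,y)\,dy. \tag{5.5}$$

Suppose $\delta\ge1$. The region $d(x,y)>\delta/2$ contributes $\varepsilon(\delta)$ to the integral, by Eq. (5.2). So does the region $d(x,y)\le\delta/2$, because $\nabla_xG$ has zero mean on circles about $x$. With Eq. (5.3), we obtain $\rho\nabla U=\varepsilon(\delta)$.

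To divide by $\rho$, apply Eq. (4.2) to $s_w$ at the point $x$, with $j=0$. The resulting form is

$$h\mapsto h(x)^3\prod_a\big([w_a,x]\,h(w_a)\big)^{n_a}.$$

Equation (4.4) and Lemma 2(a), (b), (d) give $\rho(x)\ge c(D+\delta)^{-C}$. Therefore

$$\nabla U(x)=\varepsilon(\delta(x))\qquad(\delta(x)\ge1). \tag{5.6}$$

Integrating Eq. (5.4) over the disc of radius $r$ about $w_a$ and using Eq. (5.6) on its boundary proves Eq. (3.4).

If $\delta(x)\ge2$, the same integration over the unit disc about $x$ shows that the mean of $\rho-\rho_\infty$ there is $\varepsilon(\delta)$. Equation (5.3) turns this into the pointwise bound (3.3). For $\delta(x)<2$ that bound follows from $\rho\le1$.

### (B) *Statistics*

For $k=1$, $Z$ is constant by symmetry and Eq. (3.5) is trivial. For $k\ge2$ we first show that each screening cloud is nearly circular.

Split the integral (2.3) for $J(w_a)$ at the distance $d_0/2$ from $w_a$, writing $J(w_a)=J_{\rm in}+J_{\rm out}$. For $b\ne a$ and $j<n_b$, Lemma 1 gives

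$$\|\psi_j(w_b)\hat J_{\rm in}\Psi\|\le Ce^{-cd_0}.$$

For $j<n_a$ we have $\psi_j(w_a)J(w_a)\Psi=(J(w_a)+j)\psi_j(w_a)\Psi=0$. Since $J(w_a)$ commutes with $P$, Lemma 1 also gives

$$\|\psi_j(w_a)\hat J_{\rm in}\Psi\|=\|\psi_j(w_a)\hat J_{\rm out}\Psi\|\le Ce^{-cd_0}.$$

The commutator bound used in (A) gives $\|\Lambda^\mu\hat J_{\rm in}\Psi\|\le CD^C$. By Lemma 3,

$$\|(\hat J_{\rm in}\Psi)^\perp\|=\varepsilon(d_0). \tag{5.7}$$

Let $d(y,w_a)\le d_0/4$, and let $\varphi$ be the azimuth of $y$ about $w_a$. Then

$$|\partial_\varphi\rho(y)|=c_0^2\,\big|\langle[\hat J_{\rm in}+\hat J_{\rm out},\hat\nu_0(y)]\rangle\big|=\varepsilon(d_0). \tag{5.8}$$

Here we used Eq. (5.7) for $\hat J_{\rm in}$ and Eq. (2.6) for $\hat J_{\rm out}$.

Next we differentiate $Z$. A uniform density exerts no force, so

$$\nabla_{w_a}\log Z=n_a\int\nabla_{w_a}G(w_a,y)\,(\rho(y)-\rho_\infty)\,dy .$$

By Eq. (3.3), the region outside the discs of radius $d_0/4$ about the vortices contributes $\varepsilon(d_0)$. By Eq. (5.8), we may replace $\rho$ in each disc by its angular average, with an error of the same size.

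The disc about $w_a$ then contributes zero. For a circle about $w_b$ that does not enclose $w_a$, Jensen's formula shows that the mean of $G(w_a,\cdot)$ is $G(w_a,w_b)$ plus a function of the radius. Each other cloud therefore acts as a point charge, whose value is given by Eq. (3.4):

$$\nabla_{w_a}\log Z=-\sum_{b\ne a}\frac{n_an_b}3\,\nabla_{w_a}G(w_a,w_b)+\varepsilon(d_0).$$

This is Eq. (3.5).

With the spinors $(z_a,1)$ in place of $w_a$, the unnormalized state is holomorphic in the $z_a$ and symmetric under permutations of equal vorticities. Its squared norm is $\mathcal Z=Z\prod_a(1+|z_a|^2)^{n_aN}$, so

$$i\langle\Psi_w|d\Psi_w\rangle=-{\rm Im}\sum_a\frac{\partial\log\mathcal Z}{\partial z_a}\,dz_a. \tag{5.9}$$

We have $|[w_a,w_b]|^2=4R^2|z_a-z_b|^2/\big((1+|z_a|^2)(1+|z_b|^2)\big)$ and $N+(n-n_a)/3=(Q+3-n_a)/3$. Equation (3.5) therefore says that

$$\log\mathcal Z=\sum_a\frac{n_a(Q+3-n_a)}3\log(1+|z_a|^2)-\sum_{a<b}\frac{n_an_b}3\log|z_a-z_b|^2$$

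up to a real function with gradient $\varepsilon(d_0)$. Inserting this in Eq. (5.9) and integrating gives Eq. (3.6). This proves Theorem 1. ∎

### (C) *Angular momentum of charged and neutral vortices*

The state (3.7) is an eigenstate of $J(o)$, so its one-body density matrix is diagonal in the orbitals $e_j^o$. The orbitals in $X$ are empty in $\Psi_o$, and filling them adds $\sum_{l\in X}|e_l^o|^2$ to the density. Equation (3.3) with $D=1$ gives the exponential bound in Theorem 2.

Consequently $q(r)$ and $S(r)$ differ from the integrals over the whole sphere by $O(e^{-cr})$. Those integrals follow from

$$\int\rho_\infty\,dx=N+\frac n3,\qquad \int W\rho_\infty\,dx=\frac Q2\Big(N+\frac n3\Big),\qquad \int W\rho\,dx=\frac{N(Q+n)}2+\sum_{l\in X}l .$$

The last expression is the eigenvalue of $J(o)$. Using $3N-Q=3-n$, we obtain the values of $q$ and $S$ in Eq. (3.8).

Each orbital satisfies

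$$\Big(Q\sin^2\frac\theta2-j\Big)|e_j^o|^2=-\frac12\sin\theta\;\partial_\theta|e_j^o|^2 .$$

Summing over orbitals and integrating by parts, we find

$$L(r)=\int_{B_r}\cos\theta\,(\rho-\rho_\infty)\,dx-\pi R^2\sin^2(r/R)\,(\rho-\rho_\infty)\big|_{\partial B_r}.$$

The boundary term is $O(e^{-cr})$. Substituting $\cos\theta=1-2(W+1)/(Q+2)$ gives the value of $L$. This proves Theorem 2. ∎

## §6. Summary and discussion

We have proved that the $\nu=1/3$ Laughlin liquid screens its vortices exponentially, with constants independent of the number of electrons. A unit vortex expels one third of an electron. An exchange of two unit vortices changes $\arg(z_1-z_2)$ by $\pm\pi$, and so adds $\pm\pi/3$ to the area term of the Berry phase. These are the values predicted in Refs. 1) and 2).

The relation $eL_{\rm v}=Q_{\rm v}$ of Ref. 4) holds for the fully correlated states (3.7) in the thermodynamic limit, and Eq. (3.8) gives its exact curvature correction. In that limit the neutral vortex has neither charge nor kinetic angular momentum, but it has spin two.

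The quasihole spin $n(3-n)/6$ appears both in the density profile and in the Berry phase. Its value was known from arguments that assume screening.$^{16)}$ Over the whole sphere, the integrals in Theorem 2 are elementary sum rules. The new statement is that they are saturated within a distance independent of $N$.

The results have several limits:

- The constants are not explicit, and the total vorticity is fixed.
- The factor $D^C$ is harmless for one or two vortices. For three or more, Eqs. (3.5) and (3.6) are useful when $d_0$ exceeds a constant times $\log D$.
- Braiding is treated only for quasiholes. The states (3.7) with $X\neq\emptyset$ are trial states.
- We have not treated eigenstates of the Coulomb interaction, or the creation energies computed in Ref. 4).

## Appendix

We prove Lemma 2. The gap is not needed here. The use of Lagrange polynomials with nodes at the particles of a Coulomb gas is borrowed from Ameur.$^{17)}$

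Let $\mathbb E$ denote the expectation for the probability density $|\Psi_o|^2$. Put

$$f=\frac p{p(o)}=\prod_i\big(v-t_i[\,\cdot\,,o]\big),\qquad t_i=\frac{v_{x_i}}{[x_i,o]} .$$

Then $\Phi_s=F\Psi_o$ with $F=s(f)$, and $\|\Phi_s\|^2=\mathbb E|F|^2$. The function $F$ is a polynomial of degree at most $n$ in each $t_i$. Its part $F_m$ of total degree $m$ gives the component of $\Phi_s$ with $\Lambda=1+m$. In particular $\Lambda\ge1$.

Rotation invariance of $|\Delta|$ gives, for every unit spinor $y$,

$$\mathbb E|f(y)|^{2n}=1. \tag{A.1}$$

**Proof of (d).** By Eq. (A.1) and Hölder's inequality,

$$\mathbb E|f(y_1)\cdots f(y_n)|^2\le\prod_i|y_i|^{2N}$$

for spinors $y_i$ of any length. The operator $e^{\tau(\Lambda-1)}$ multiplies each $t_i$ by $e^\tau$. This amounts to replacing each vortex spinor $(u,v)$ by $(e^\tau u,v)$. For the spinors in question $|u|\le D/R$. With $\tau=D^{-2}$, their new squared lengths are at most $1+C/N$, which proves (d).

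**Proof of (c).** Let $f^{(j)}$ be the term of $f$ proportional to $u^jv^{N-j}$. It has degree $j$ in the $t_i$. It is also an angular Fourier component of $f$, so Eq. (A.1) gives $\mathbb E|f^{(j)}(y)|^{2n}\le1$. Choosing $y$ to maximize $|u^jv^{N-j}|$, we get $\mathbb E\|f^{(j)}\|_0^{2n}\le1$.

We have $\langle y\rangle\le1+\pi R|u_y|$, and $|u|^{j+\kappa}|v|^{N-j}$ is largest at $|u|^2=(j+\kappa)/(N+\kappa)$. Hence $\|f^{(j)}\|_\kappa\le C(1+j)^{\kappa/2}\|f^{(j)}\|_0$.

Now $F_m$ is the coefficient of $\tau^m$ in $s(\sum_{j\le m}\tau^jf^{(j)})$. Cauchy's estimate and Minkowski's inequality give

$$(\mathbb E|F_m|^2)^{1/2}\le C(1+m)^{n(1+\kappa/2)}|s|_\kappa .$$

Part (c) follows for any integer $\mu>n(1+\kappa/2)+1$.

**Proof of (a).** Equation (4.2) gives $\omega=c_n^2\|\psi_n(o)\Psi_o\|^2\le C$.

For the lower bound, let $f_i$ be $f$ without its $i$-th factor. Put $\ell_0=f$ and $\ell_i=[\,\cdot\,,o]f_i$. The nodes $o,x_1,\dots,x_N$ are almost surely distinct, and interpolation at them gives

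$$g=g(o)\,\ell_0+\sum_{i=1}^N\frac{g(x_i)}{\ell_i(x_i)}\,\ell_i\qquad(g\in\mathcal P_N). \tag{A.2}$$

The factor $|f_i(x_i)|^{-6}$ moves the Coulomb charge of electron $i$ to $o$. Therefore

$$\mathbb E\sum_i\langle x_i\rangle^{-2n-3}|f_i(x_i)|^{-6}=\omega\int\langle x\rangle^{-2n-3}|[x,o]|^{2n}dx\le C\omega .$$

The bound $\rho\le1$ gives

$$\mathbb E\sum_i\langle x_i\rangle^{-(4n+9)/5}|[x_i,o]|^{-6/5}\le C .$$

By Hölder's inequality with exponents $6$ and $6/5$,

$$\mathbb E\,Y\le C\omega^{1/6},\qquad Y=\sum_i\frac{\langle x_i\rangle^{-n-2}}{|\ell_i(x_i)|}. \tag{A.3}$$

Take $g=[\,\cdot\,,o]\,v^{N-1}$ in Eq. (A.2), divide by $[\,\cdot\,,o]$, and evaluate at $o$. The result is

$$1=\sum_i\frac{g(x_i)}{\ell_i(x_i)} .$$

Since $\|g\|_{n+2}\le C$, this implies $Y\ge c$ almost surely. Equation (A.3) then gives $\omega\ge c$.

**Proof of (b).** For a set $I$ of at most $n$ electrons, let $M_I$ be the maximum of $|F|$ over $|t_i|\le1$, $i\in I$, with the other variables fixed. In particular $M_\emptyset=|F|$. We first show that

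$$\mathbb E\sum_{|I|\le n}M_I^2\prod_{i\in I}\langle x_i\rangle^{-4n-3}\le C\|\Phi_s\|^2. \tag{A.4}$$

A nonzero polynomial $\phi(t)$ of degree at most $n$, evaluated at $t_y=v_y/[y,o]$, factorizes with unit spinors $y_l$ as

$$\phi(t_y)=\lambda\prod_{l=1}^n\frac{[y,y_l]}{[y,o]}=\lambda\prod_{l=1}^n\big(v_{y_l}-[y_l,o]\,t_y\big).$$

For $|t|\le1$ the $l$-th factor has modulus at most $\langle y_l\rangle$, and $\langle y_l\rangle\le\langle y\rangle(1+d(y,y_l))$. Hence

$$\max_{|t|\le1}|\phi(t)|\le C\,|\phi(t_y)|\,\langle y\rangle^{2n}\prod_l\Big(1+\frac1{d(y,y_l)}\Big).$$

Take logarithms and average $y$ over a unit disc. The singularities are integrable, uniformly in the $y_l$. Applying the result to one variable after another gives

$$\log M_I\le{\rm Av}_I\log|F|+2n\sum_{i\in I}\log\langle x_i\rangle+C,$$

where ${\rm Av}_I$ averages each variable $i\in I$ over the unit disc about $x_i$.

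The sub-mean inequality gives $\log|\Psi_o|\le{\rm Av}_I\log|\Psi_o|+C$. Adding the two bounds and using Jensen's inequality, we obtain

$$M_I^2\,|\Psi_o|^2\le C\prod_{i\in I}\langle x_i\rangle^{4n}\;{\rm Av}_I|\Phi_s|^2 .$$

Multiply by $\prod_{i\in I}\langle x_i\rangle^{-4n-3}$, integrate, and sum over $I$. The $m$-point densities of $\Phi_s$ are at most $\|\Phi_s\|^2$, and $\int\langle x\rangle^{-3}dx\le C$. This proves Eq. (A.4).

By Markov's inequality, Eqs. (A.3) and (A.4), part (a) and $\rho\le1$, each of the following events has probability at least $3/4$ for suitable constants:

1. $Y\le C$.
2. No electron lies within distance $c$ of $o$, so that all $|t_i|\le C$.
3. $M_I\le C\|\Phi_s\|\prod_{i\in I}\langle x_i\rangle^{2n+2}$ for all $|I|\le n$.

Fix one configuration with distinct nodes in which all three hold.

Let $\tilde s$ be the symmetric multilinear form associated with $s$. Given $i_1,\dots,i_n\in\{0,\dots,N\}$, let $I$ be the set of nonzero indices among them, and let $f_I$ be $f$ without the factors in $I$. Each $\ell_{i_l}$ equals $f_Ih$ for some $h\in\mathcal P_{|I|}$. By event 2, the coefficients of $h$ in the basis $[\,\cdot\,,o]^jv^{|I|-j}$ are bounded by $C$.

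In this basis, the products $\prod_{i\in I}(v-t'_i[\,\cdot\,,o])$ with $|t'_i|\le1$ cover a fixed open subset of the affine hyperplane on which the coefficient of $v^{|I|}$ is one. The form $h\mapsto s(f_Ih)$ is bounded by $M_I$ on that set. By homogeneity and the equivalence of norms in bounded dimension, its coefficients are at most $CM_I$. Thus

$$|\tilde s(\ell_{i_1},\dots,\ell_{i_n})|\le CM_I .$$

Expanding $s(g)$ by Eq. (A.2) and using event 3, we conclude that

$$|s(g)|\le C\|\Phi_s\|\Big(|g(o)|+\sum_i\langle x_i\rangle^{2n+2}\frac{|g(x_i)|}{|\ell_i(x_i)|}\Big)^n\le C\|\Phi_s\|\,(1+Y)^n\,\|g\|_{3n+4}^n .$$

With event 1, this is (b). ∎
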